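\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bw}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rank}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title[Minimal Pencils and Geometric Syzygies]{Minimal Pencils and the
Geometric Syzygy Conjecture in Even Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give an elementary proof of Kemeny's theorem that the last linear syzygy
space of a general canonical curve of even genus is spanned by syzygies of
minimal rank. The proof uses only classical Brill--Noether theory and linear
algebra, applies to every Petri general curve, and establishes Voisin's
vanishing theorem in even genus along the way.
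\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}
Let $C$ be a smooth complex projective curve of genus $g=2k\geq 4$, and put
$V=H^0(\omega_C)$. The \emph{linear syzygy space} $K_{p,1}(C,\omega_C)$ of
\cite{G1} is the homology of
$$\bw^{p+1}V\xrightarrow{\ \delta\ }\bw^pV\otimes V
\xrightarrow{\ \delta\ }\bw^{p-1}V\otimes H^0(\omega_C^{2}),$$
where
$\delta(v_1\wedge\dots\wedge v_n\otimes f)=\sum_i(-1)^{i-1}
v_1\wedge\dots\widehat{v_i}\dots\wedge v_n\otimes v_if$.
For a subspace $F\subseteq V$, write $K_{p,1}(C,\omega_C,F)$ for the space of
classes having a representative in $\bw^pF\otimes V$. The \emph{rank} of a
syzygy is the least dimension of such an $F$. A nonzero syzygy has rank at
least $p+1$, because a nonzero tensor $v_1\wedge\dots\wedge v_p\otimes v$ with
$p\geq1$ is never a cycle.\medskip

For general $C$, Voisin proved that $K_{k,1}(C,\omega_C)=0$, \cite{V2}. The
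Geometric Syzygy Conjecture in even genus asks whether the last nonzero space,
$K_{k-1,1}(C,\omega_C)$, is spanned by syzygies of low rank, by analogy with
Green's theorem on quadrics of rank four \cite{G2}. Von Bothmer settled this for
$g\leq 8$, \cite{vB2}. Kemeny \cite{K1}, \cite{K2} proved it for all even $g$,
in the precise form that the rank $k$ syzygies attached to the minimal pencils
$A\in W^1_{k+1}(C)$ suffice.\medskip

We give a short proof of Kemeny's theorem. The only property of $C$ that we need
is the following:
\begin{itemize}
\item[(P)] For every $A\in W^1_{k+1}(C)$, the Petri map
$H^0(A)\otimes H^0(\omega_C\otimes A^{-1})\to V$ is injective.
\end{itemize}
A general curve satisfies (P), by the Gieseker--Petri Theorem \cite{Gi}.

\begin{thm}\label{main}
Let $C$ be a curve of genus $2k\geq 4$ satisfying \textup{(P)}, for instance a
general curve. Then $K_{k-1,1}(C,\omega_C)$ is spanned by the rank $k$ syzygies
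$$\alpha\in K_{k-1,1}\big(C,\omega_C,\,s\cdot H^0(\omega_C\otimes A^{-1})\big),
\qquad A\in W^1_{k+1}(C),\quad 0\neq s\in H^0(A).$$
\end{thm}

The section $s$, which embeds $H^0(\omega_C\otimes A^{-1})$ in $V$, is left
implicit in the notation of \cite{K1}. The proof occupies Sections
\ref{pencils}--\ref{span} and quotes no theorem about syzygies. In Section
\ref{k3}, which is not needed for Theorem \ref{main}, we deduce Kemeny's
companion result on K3 surfaces.

\section{Method and Relation to Earlier Proofs}
The proof in \cite{K1} places $C$ on a K3 surface $X$ with Lazarsfeld--Mukai
bundle $E$, as von Bothmer had proposed \cite{vB1}, and has three parts.
Voisin's theorem gives the dimension of $K_{k-1,1}$. A cohomology computation
for secant bundles on a blow-up of $X\times\PP(H^0(E))$ identifies this space
with $\Sym^{k-2}H^0(E)$. Finally, a spanning result taken from the proof of
\cite[Prop.~7]{V2} permits the passage from $X$ to $C$. Shorter proofs of the
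first part, still on $X$, were later found by Kemeny \cite{K2} and Rathmann
\cite{R}, and a proof via the tangent developable is given in \cite{AFPRW}. For
the other linear syzygy spaces and for positive characteristic, see \cite{K3},
\cite{KW}.\medskip

We stay on the curve. It has $N=\frac{1}{k+1}\binom{2k}{k}$ minimal pencils, and
for any two distinct ones $A,B$ the bundle
$\omega_C\otimes A^{-1}\otimes B^{-1}$ has a nonzero section. We use this fact
twice. First, it makes the Pl\"ucker vectors of the spaces
$s\cdot H^0(\omega_C\otimes A^{-1})$ orthogonal for different pencils, so that
they span $\bw^kV$ by a count. Testing a cycle against these vectors gives
$K_{k,1}=0$, whence $\dim K_{k-1,1}=\frac12(k-1)N$. Second, we write down $k-1$
syzygies and $k-1$ linear forms on $K_{k-1,1}$ for each pencil. If $G$ is the
square matrix pairing them, the same fact shows that $G+(-1)^kG^{T}$ is block
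diagonal, and its blocks are visibly invertible. So $G$ has rank at least
$\frac12(k-1)N$, which is exactly what is required.\medskip

Several ingredients come from earlier work. The syzygies we write down are those
of Green and Lazarsfeld \cite[Appendix]{G1}. The idea of spanning $\bw^kV$ by
means of the minimal pencils is Voisin's; compare \cite{V1} and
\cite[Prop.~7]{V2}. The computation in Section \ref{vanishing} is related to two
steps of \cite{V2}, namely her trace argument and her use of
$H^0(\omega_C\otimes A^{-2})=0$. Its conclusion was already known for all curves
satisfying (P), by Aprodu \cite{A}, and the dimension count that follows it is
standard. What appears to be new is the use of orthogonality and of the symmetry
of $G$ in place of the K3 surface.

\section{Minimal Pencils and the Middle Exterior Power}\label{pencils}
Assume (P) from now on. For $A\in W^1_{k+1}(C)$, Riemann--Roch gives
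$h^0(\omega_C\otimes A^{-1})=h^0(A)+k-2$. As $\dim V=2k$, condition (P) forces
$h^0(A)=2$, and the Petri map is an isomorphism
\begin{equation}\label{petri}
H^0(A)\otimes H^0(\omega_C\otimes A^{-1})\xrightarrow{\ \sim\ }V .
\end{equation}
Since $\omega_C$ is base point free, so are $A$ and $\omega_C\otimes A^{-1}$.
The base point free pencil trick says that, for any line bundle $B$, the kernel
of $H^0(A)\otimes H^0(B)\to H^0(A\otimes B)$ is $H^0(B\otimes A^{-1})$. In
particular,
\begin{equation}\label{double}
H^0(\omega_C\otimes A^{-2})=0 .
\end{equation}
The tangent space to $W^1_{k+1}(C)$ at $A$ is the annihilator of the image of
the Petri map \cite[IV, (4.2)]{ACGH}. Thus $W^1_{k+1}(C)$ is finite and reduced,
and so its cardinality is Castelnuovo's number \cite[VII, (4.4)]{ACGH}
$$N=\frac{1}{k+1}\binom{2k}{k}.$$

Fix an identification $\bw^{2k}V=\C$. For each $A$, choose bases $s_A,t_A$ of
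$H^0(A)$ and $e_1,\dots,e_k$ of $H^0(\omega_C\otimes A^{-1})$. For $z\in\C$ put
\begin{gather*}
s_A(z)=s_A+zt_A,\qquad
F_A(z)=s_A(z)\cdot H^0(\omega_C\otimes A^{-1})\subseteq V,\\
a_A(z)=s_A(z)e_1\wedge\dots\wedge s_A(z)e_k\in\bw^kV .
\end{gather*}
Since $s_A(w)=s_A(z)+(w-z)t_A$, we have
$$a_A(z)\wedge a_A(w)=(w-z)^k\,s_Ae_1\wedge\dots\wedge s_Ae_k\wedge
t_Ae_1\wedge\dots\wedge t_Ae_k.$$
The last wedge product is nonzero by \eqref{petri}. We rescale $t_A$ so that
\begin{equation}\label{same}
a_A(z)\wedge a_A(w)=(w-z)^k .
\end{equation}

\begin{lem}\label{orth}
If $A,B\in W^1_{k+1}(C)$ are distinct, there is a nonzero
$\eta\in H^0(\omega_C\otimes A^{-1}\otimes B^{-1})$. Consequently
$a_A(z)\wedge a_B(w)=0$ for all $z,w$.
\end{lem}
\begin{proof}
We have $H^0(B\otimes A^{-1})=0$, so the pencil trick gives
$h^0(A\otimes B)\geq4$. As $\chi(A\otimes B)=3$, the section $\eta$ exists. The
nonzero vector $s_A(z)s_B(w)\eta$ lies in both $F_A(z)$ and $F_B(w)$, which
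gives the second claim.
\end{proof}

We will use the following remark twice.
\begin{itemize}
\item[$(*)$] If $S\subseteq\C$ has $n+1$ elements, then the matrix
$\big((w-z)^n\big)_{z,w\in S}$ is invertible.
\end{itemize}
Indeed, the binomial theorem factors it into two Vandermonde matrices and a
diagonal matrix with entries $\pm\binom nj$.

\begin{prop}\label{basis}
For any set $S\subseteq\C$ with $k+1$ elements, the vectors $a_A(z)$ with
$A\in W^1_{k+1}(C)$ and $z\in S$ form a basis of $\bw^kV$.
\end{prop}
\begin{proof}
Their Gram matrix for the wedge pairing is block diagonal by Lemma \ref{orth},
with invertible blocks by \eqref{same} and $(*)$. So they are independent, and
there are $(k+1)N=\binom{2k}{k}$ of them.
\end{proof}

\section{Vanishing of $K_{k,1}$}\label{vanishing}
\begin{thm}[Voisin]\label{voisin}
We have $K_{k,1}(C,\omega_C)=0$.
\end{thm}
\begin{proof}
View $\beta\in\bw^kV\otimes V$ as a multilinear form $\beta(y_1,\dots,y_k;y)$ on
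$V^\vee$, alternating in the first $k$ arguments. The boundaries are the forms
alternating in all $k+1$ arguments. Suppose $\beta$ is a cycle. This means that
\begin{equation}\label{cycle}
\beta(\dots,x,\dots;x)=0
\end{equation}
whenever $x\in V^\vee$ is evaluation at a point of $C$, in any trivialization of
$\omega_C$ at that point. After subtracting a boundary, we may assume that the
total antisymmetrization of $\beta$ is zero, that is,
\begin{equation}\label{normal}
\beta(y_1,\dots,y_k;y)=\sum_{i=1}^k
\beta(y_1,\dots,y_{i-1},y,y_{i+1},\dots,y_k;y_i).
\end{equation}
We show that $\beta=0$.\medskip

Fix $A$ and $z$ such that the divisor $D=p_0+\dots+p_k$ of $s_A(z)$ is reduced.
This excludes only finitely many $z$. Let $x_i\in V^\vee$ be evaluation at
$p_i$. Since $h^0(D)=2$ and $h^0(D-p_i)=1$, Riemann--Roch shows that any $k$ of
the $x_i$ form a basis of the annihilator of $F_A(z)=H^0(\omega_C(-D))$. We may
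therefore scale them so that $x_0=x_1+\dots+x_k$. Define $f,f_1,\dots,f_k\in V$,
as linear forms on $V^\vee$, by
$$f(y)=\beta(x_1,\dots,x_k;y),\qquad
f_i(y)=\beta(x_1,\dots,x_{i-1},y,x_{i+1},\dots,x_k;x_i).$$
Expand both occurrences of $x_0$ in the equation
$\beta(x_0,y,x_3,\dots,x_k;x_0)=0$. By alternation and \eqref{cycle}, only two
terms survive:
$$0=\beta(x_1,y,x_3,\dots,x_k;x_2)+\beta(x_2,y,x_3,\dots,x_k;x_1)
=f_2(y)-f_1(y).$$
The same argument applies to any two indices, so the $f_i$ are all equal. By
\eqref{normal}, $f_i=f/k$.\medskip

For $1\leq i\leq k$, choose a local coordinate $\tau$ at $p_i$ and a local
trivialization of $\omega_C$, giving evaluation maps $x(\tau)$ with $x(0)=x_i$.
By \eqref{cycle},
$$\beta(x_1,\dots,x_{i-1},x(\tau),x_{i+1},\dots,x_k;x(\tau))=0 .$$
Taking the value and the derivative at $\tau=0$, we find
$$f(x(0))=0,\qquad f_i(x'(0))+f(x'(0))=\tfrac{k+1}{k}f(x'(0))=0 .$$
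Thus the differential $f$ vanishes to order at least two at $p_1,\dots,p_k$.
Renumbering the points of $D$ changes $x_1\wedge\dots\wedge x_k$, and hence $f$,
only by a nonzero scalar, so the same holds at $p_0$. Therefore
$f\in H^0(\omega_C(-2D))$, and $f=0$ by \eqref{double}.\medskip

As a linear form on $\bw^kV$, the element $x_1\wedge\dots\wedge x_k$ is a
nonzero multiple of $a_A(z)\wedge-$, since both factor through the line
$\bw^k(V/F_A(z))$. We have shown that the contraction of $\beta$ with this form
is zero. These forms span $(\bw^kV)^\vee$ by Proposition \ref{basis}, so
$\beta=0$.
\end{proof}

\begin{cor}\label{dim}
We have $\dim K_{k-1,1}(C,\omega_C)=\frac12(k-1)N=\binom{2k-1}{k-2}$.
\end{cor}
\begin{proof}
Let $M$ be the kernel of $V\otimes\OO_C\to\omega_C$, a bundle of rank $2k-1$,
determinant $\omega_C^{-1}$ and slope $-2$. The space of cycles in
$\bw^pV\otimes V$ is $H^0(\bw^pM\otimes\omega_C)$, and the space of boundaries is
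isomorphic to $\bw^{p+1}V$. Since $\bw^{k-1}M^\vee\simeq\bw^kM\otimes\omega_C$,
Serre duality and Theorem \ref{voisin} give
$$h^1(\bw^{k-1}M\otimes\omega_C)=h^0(\bw^kM\otimes\omega_C)
=\tbinom{2k}{k+1}=kN .$$
The bundle $\bw^{k-1}M\otimes\omega_C$ has slope $g$, so its Euler
characteristic equals its rank $\binom{2k-1}{k-1}=\frac12(k+1)N$. Hence
\[
\dim K_{k-1,1}(C,\omega_C)=\tfrac12(k+1)N+kN-(k+1)N=\tfrac12(k-1)N.\qedhere
\]
\end{proof}

\section{Generation of $K_{k-1,1}$}\label{span}
Using \eqref{petri}, define a nilpotent endomorphism $\xi_A$ of $V$ by
$$\xi_A(s_Ae)=t_Ae,\qquad \xi_A(t_Ae)=0,\qquad
e\in H^0(\omega_C\otimes A^{-1}).$$
Then $\xi_A(s_A(z)e)=t_Ae$ for every $z$. Extend $\xi_A$ to $\bw^\bullet V$ by
the rule $\xi_A(b\wedge c)=\xi_Ab\wedge c+b\wedge\xi_Ac$. With a prime denoting
the derivative in $z$, we have $\xi_Aa_A(z)=a_A'(z)$.\medskip

Define $\sigma_{A,z}=(1\otimes\xi_A)\,\delta a_A(z)\in\bw^{k-1}F_A(z)\otimes V$.
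Explicitly,
$$\sigma_{A,z}=\sum_{i=1}^k(-1)^{i-1}\,s_A(z)e_1\wedge\dots
\widehat{s_A(z)e_i}\dots\wedge s_A(z)e_k\otimes t_Ae_i .$$
This is a cycle, because each coefficient of $\delta\sigma_{A,z}$ has the form
$\pm\big(s_A(z)e_i\cdot t_Ae_j-s_A(z)e_j\cdot t_Ae_i\big)=0$. Next, define a
linear form $\ell_{A,z}$ on $\bw^{k-1}V\otimes V$ by
\begin{equation}\label{ell}
\ell_{A,z}(b\otimes v)=k\,a_A(z)\wedge\xi_Av\wedge b\;+\;a_A'(z)\wedge v\wedge b .
\end{equation}

\begin{lem}\label{pairing}
Let $A,B\in W^1_{k+1}(C)$ be distinct and let $z,w\in\C$. Then
\begin{enumerate}
\item[(i)] $\ell_{A,z}$ vanishes on boundaries;
\item[(ii)] $\ell_{A,z}(\sigma_{A,w})=-k(k-1)(w-z)^{k-2}$;
\item[(iii)] $\ell_{A,z}(\sigma_{B,w})=(-1)^{k-1}\ell_{B,w}(\sigma_{A,z})$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) For $c\in\bw^kV$ we have
$$\ell_{A,z}(\delta c)=k\,a_A(z)\wedge\xi_Ac+k\,a_A'(z)\wedge c
=k\,\xi_A\big(a_A(z)\wedge c\big).$$
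This vanishes, as $\xi_A$ acts on $\bw^{2k}V$ by its trace.\smallskip

(ii) The first term of \eqref{ell} vanishes on $\sigma_{A,w}$, since
$\xi_A(t_Ae_i)=0$. The second term gives $a_A'(z)\wedge a_A'(w)$, which equals
$\partial_z\partial_w(w-z)^k$ by \eqref{same}.\smallskip

(iii) On $\sigma_{B,w}$, the second term of \eqref{ell} gives
$a_A'(z)\wedge a_B'(w)$. This is zero, by differentiating the identity in Lemma
\ref{orth}. To compute the first term, take $\eta$ as in that lemma and put
$$u=s_A(z)s_B(w)\eta,\qquad v=t_At_B\eta .$$
Then $\xi_A\xi_Bu=\xi_A(s_A(z)t_B\eta)=v$, and likewise $\xi_B\xi_Au=v$. As
$0\neq u\in F_A(z)\cap F_B(w)$, we can write
$$a_A(z)=u\wedge b_A,\qquad a_B(w)=u\wedge b_B,\qquad b_A,b_B\in\bw^{k-1}V .$$
Thus $\sigma_{B,w}$ is the sum of $b_B\otimes\xi_Bu$ and of terms whose first
factor is divisible by $u$. The latter are killed by wedging with $a_A(z)$, so
$$\ell_{A,z}(\sigma_{B,w})=k\,u\wedge b_A\wedge v\wedge b_B
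=(-1)^{k-1}k\,u\wedge v\wedge b_A\wedge b_B .$$
Exchanging $(A,z)$ with $(B,w)$ fixes $u$ and $v$ and interchanges $b_A$ and
$b_B$. This multiplies the right side by $(-1)^{(k-1)^2}=(-1)^{k-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{pairing} (i), each $\ell_{A,z}$ induces a linear form on
$K_{k-1,1}(C,\omega_C)$. By (ii), the class
$[\sigma_{A,z}]\in K_{k-1,1}(C,\omega_C,F_A(z))$ is nonzero, so it has rank
exactly $k$.\medskip

Fix a set $S\subseteq\C$ with $k-1$ elements, and consider the square matrix
$$G=\big(\ell_{A,z}(\sigma_{B,w})\big),\qquad
(A,z),\,(B,w)\in W^1_{k+1}(C)\times S,$$
of size $(k-1)N$. By (iii), the matrix $G+(-1)^kG^{T}$ is block diagonal. By
(ii), each of its blocks equals
$$-2k(k-1)\big((w-z)^{k-2}\big)_{z,w\in S},$$
which is invertible by $(*)$. Therefore
$$(k-1)N=\rk\big(G+(-1)^kG^{T}\big)\leq 2\rk G .$$
So the classes $[\sigma_{B,w}]$ span a space of dimension at least
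$\frac12(k-1)N$. By Corollary \ref{dim}, this space is all of
$K_{k-1,1}(C,\omega_C)$.
\end{proof}

\section{A Consequence for K3 Surfaces}\label{k3}
Kemeny obtained his theorem from a statement on K3 surfaces. We close by
reversing this implication. Let $X$ be a K3 surface whose Picard group is
generated by an ample $L$ with $(L)^2=4k-2$, and let $E$ be its rank two
Lazarsfeld--Mukai bundle. We use the following standard facts, \cite{L},
\cite[\S 2]{V2}. The bundle $E$ is globally generated, $\det E=L$,
$h^1(E)=h^2(E)=0$, and $U=H^0(E)$ has dimension $k+2$. Every nonzero $s\in U$ has
a finite zero scheme $Z(s)$, and $F_s=H^0(L\otimes I_{Z(s)})$ equals
$s\wedge U\simeq U/\C s$. A general $C\in|L|$ satisfies (P), and every divisor of
a minimal pencil on $C$ is of the form $Z(s)$. Moreover, restriction gives an
isomorphism $K_{k-1,1}(X,L)\simeq K_{k-1,1}(C,\omega_C)$, \cite[(3.b.7)]{G1}.

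\begin{cor}[Kemeny]
Each space $K_{k-1,1}(X,L,F_s)$ is a line, and there is an isomorphism
$\Sym^{k-2}U\simeq K_{k-1,1}(X,L)$ taking $s^{k-2}$ to a generator of this line.
In other words, $[s]\mapsto K_{k-1,1}(X,L,F_s)$ is the Veronese map of degree
$k-2$.
\end{cor}
\begin{proof}
Let $R$ be the kernel of $U\otimes\OO_X\to E$. Away from $Z(s)$, the map
$s\wedge-$ identifies $R$ with the kernel of $F_s\otimes\OO_X\to L$. By Hartogs'
theorem, $\bw^{k-1}(s\wedge-)$ therefore identifies
$$H^0(\bw^{k-1}R\otimes L)\simeq H^0(R^\vee)\simeq U^\vee$$
with the space of cycles in $\bw^{k-1}F_s\otimes H^0(L)$. The boundaries in this
space are $\delta(\bw^kF_s)$. As $[s]$ moves in $\PP=\PP(U)$, the spaces $F_s$
form the bundle $T_\PP(-2)$, of rank $k+1$ and degree $-k$. The cycles form the
bundle $U^\vee\otimes\OO_\PP(1-k)$, and the boundaries form a subbundle of rank
$k+1$ and degree $-k^2$. The quotient is a line subbundle of
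$K_{k-1,1}(X,L)\otimes\OO_\PP$ of degree $(k+2)(1-k)+k^2=2-k$. This gives a
linear map $\varphi:\Sym^{k-2}U\to K_{k-1,1}(X,L)$ taking $s^{k-2}$ to a
generator of the line $K_{k-1,1}(X,L,F_s)$.\medskip

Let $C\in|L|$ be general. If $Z(s)$ is the divisor of $s_A(z)$, then restriction
embeds this line in $K_{k-1,1}(C,\omega_C,F_A(z))$. A cycle in
$\bw^{k-1}F_A(z)\otimes V$ amounts to a tuple $v_1,\dots,v_k\in V$ with
$e_iv_j=e_jv_i$. As the $e_i$ have no common zero, $v_i=re_i$ for some
$r\in H^0(A)$. Here $r=s_A(z)$ gives a boundary and $r=t_A$ gives
$\sigma_{A,z}$. So the line restricts to $\C[\sigma_{A,z}]$. These classes span
by Section \ref{span}, so $\varphi$ is surjective. By Corollary \ref{dim}, it is
an isomorphism.
\end{proof}

\end{document}
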